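\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newcommand{\N}{\mathcal N}
\renewcommand{\O}{\mathcal O}
\newcommand{\A}{\mathbb A}
\renewcommand{\P}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\pic}{Pic}
\DeclareMathOperator{\lie}{Lie}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\pd}{pd}

\title[N\'eron models of Jacobians with arbitrary reduction]{N\'eron models of Jacobians with arbitrary reduction, as quotients of Picard schemes}
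\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $S$ be a regular Noetherian affine scheme of dimension $d\geq1$, and $J$ the Jacobian of a smooth proper curve over a dense open $U\subset S$. We assume nothing about the reduction of the curve, and $S$ need not be excellent. We show that the functor $T\mapsto J(T_U)$ on smooth $S$-schemes has a resolution of length $d-1$ by smooth group algebraic spaces, built from generalized Jacobians of flat $S$-curves and from \'etale groups. The same holds for every abelian scheme over $U$. We determine the optimal length for each excellent normal base. The proof rests on an approximation theorem for group laws which is valid over all Noetherian rings.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{N\'eron models}
Let $A$ be an abelian scheme over a dense open $U$ of a scheme $S$. Its \emph{N\'eron functor} is the \'etale sheaf
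\[
\N_A\colon T\longmapsto A(T_U)
\]
on smooth $S$-schemes. A \emph{N\'eron model} of $A$ is a smooth algebraic space representing $\N_A$; it may be neither separated nor quasicompact. N\'eron models exist over every Dedekind scheme, excellent or not \cite{Neron,BLR}. For a Jacobian over a discrete valuation ring, Raynaud \cite{Raynaud} obtains the model, under mild hypotheses, from an exact sequence $0\to E\to P\to\N_A\to0$ with $P$ a Picard space and $E$ \'etale.

In higher dimension $\N_A$ need not be representable: we will see that this fails for some Jacobian over every regular arithmetic surface. Raynaud's description does survive, if longer sequences are allowed. A \emph{resolution} of $\N_A$ is an exact sequence
\[
\cdots\to G_2\to G_1\to G_0\to\N_A\to0
\]
of \'etale sheaves on smooth $S$-schemes, where the $G_i$ are smooth commutative group algebraic spaces over $S$. It has \emph{length $n$} if $G_i=0$ for $i>n$. A resolution of length $0$ is a N\'eron model. One of length $1$ gives a smooth quotient stack $[G_0/G_1]$ with the N\'eron mapping property, and one of length $n$ gives a smooth algebraic $n$-stack with that property.

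\subsection{Models of Jacobians}
Holmes \cite{Holmes} showed that separated N\'eron models of Jacobians of nodal curves over regular bases are governed by a combinatorial condition, alignment. Orecchia \cite{Orecchia} related their existence to monodromy. Once separatedness is given up, Jacobians of nodal curves have N\'eron models over log regular bases, for curves smooth away from the boundary \cite{HMOP}.

Our starting point is the main theorem of Poiret \cite{Poiret}. Suppose that $S$ is excellent, that all smooth $S$-schemes are locally factorial, and that the smooth curve $X_U/U$ has a nodal model over $S$. Poiret proves that its Jacobian has a N\'eron model, which is covered, \'etale-locally on $S$, by Picard spaces of nodal models. He also remarks that one could let N\'eron models be stacks. Beyond nodal reduction, Kim \cite{Kim} constructs N\'eron models for complex Lagrangian fibrations without nowhere reduced fibres, and Kaib and Werner \cite{KW} treat certain valuation rings.

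We remove both the nodal hypothesis and excellence, and we keep a description by Picard schemes, which needs no \'etale localization. The curves in that description are auxiliary: they are not models of $X_U$.

\subsection{Notation}\label{notation}
\begin{itemize}
\item All groups are commutative. Outside Section~\ref{sec:approx}, $R$ is a Noetherian normal domain unless specified otherwise, $K=\Frac R$ and $S=\spec R$.
\item For a Noetherian ring $B$ and $x=(x_1,\dots,x_n)$, we write $B\{x\}\subset B[[x]]$ for the henselization of $B[x]$ along $(x)$. It is Noetherian and ind-\'etale over $B[x]$, and the implicit function theorem holds in it.
\item \emph{Artin approximation} is the following statement \cite[Tag 0AH5]{Stacks}. Over the henselization of an excellent ring along an ideal $I$, a solution of polynomial equations in the $I$-adic completion is congruent to a true solution modulo any given power of $I$.
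\item A \emph{generalized Jacobian} is a group scheme $\pic^0(C,Z)$ of line bundles of degree $0$ on $C$ trivialized along $Z$. Here $C$ is a flat projective relative curve with geometrically integral fibres, and $Z$ is a relative effective Cartier divisor of positive degree.
\end{itemize}

\subsection{Structure of the paper, main results}
Section~\ref{sec:gen} contains generalities. In Section~\ref{sec:approx} we prove an approximation theorem (Theorem~\ref{thm:approx}) for formal solutions which are stable under a group law. It holds over any Noetherian ring, and it is what allows us to dispense with excellence. In Section~\ref{sec:jac} we show that germs of curves in a group factor through generalized Jacobians. In Section~\ref{sec:lie} we attach to $A$ a finite module $L$ of tangent vectors. In Section~\ref{sec:res} we lift a free resolution of $L$ to a resolution of $\N_A$, and obtain our main result.

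\begin{thm}[\textit{cf.} Theorem \ref{thm:main}]\label{intro:main}
Let $R$ be a Noetherian normal domain and $A$ an abelian scheme over a dense open of $\spec R$, for instance the Jacobian of any smooth proper curve.
\begin{enumerate}
\item $\N_A$ has a resolution with $G_i=P_i\times E_i$, where $P_i$ is a finite product of generalized Jacobians over $R$ and $E_i$ is \'etale.
\item If $R$ is regular of finite dimension $d\geq1$, the image of the map leaving $G_{d-1}$ is a smooth algebraic space. Hence $\N_A$ has a resolution of length $d-1$.
\item If $A$ extends to a semi-abelian scheme over $R$, it has a N\'eron model.
\end{enumerate}
\end{thm}

Part (3) contains the existence statement of \cite{Poiret}. Part (2) is N\'eron's theorem when $d=1$; that case is an input to the proof. On a regular base of dimension $d$ which is not affine, the local resolutions glue to a smooth algebraic $(d-1)$-stack with the N\'eron mapping property (Corollary~\ref{cor:stack}).

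In Section~\ref{sec:opt} we show that regularity is necessary in (2), and we find the optimal length for each excellent base.

\begin{thm}[\textit{cf.} Theorem \ref{thm:opt}]\label{intro:opt}
Let $R$ be an excellent normal domain and $n\geq0$. The following are equivalent:
\begin{enumerate}
\item $\N_A$ has a resolution of length $n$ for every abelian scheme $A$ over a dense open of $\spec R$.
\item The same holds for every Jacobian.
\item $R$ is regular, its primes of positive residue characteristic have height at most $n+1$, and its other primes have height at most $n+2$.
\end{enumerate}
\end{thm}

\section{Generalities about N\'eron functors}\label{sec:gen}

\subsection{Definitions}

An \emph{\'etale neighbourhood} of the zero section of $\A^r_B$ is an affine \'etale $\A^r_B$-scheme which maps isomorphically onto that section above it.

\begin{defi}
Let $F$ be an abelian sheaf on smooth $S$-schemes and $B$ a smooth $R$-algebra. A \emph{germ} of $F$ over $B$ is a section of $F$ on such a neighbourhood, which vanishes on the zero section, considered up to shrinking. An \emph{arc} is a germ with $r=1$.
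\end{defi}

\begin{defi}
A \emph{charted group} is a smooth separated group scheme of finite type in which some open neighbourhood of the unit section is an \'etale neighbourhood of the zero section of an affine space.
\end{defi}

The germs of a charted group over $B$ are the tuples of elements of $B\{t_1,\dots,t_r\}$ without constant term. Over an affine base, a smooth quasiprojective group with free Lie algebra is charted.

\begin{defi}
A sheaf $F$ is \emph{of group type} if
\[
F(T)=\{g\in G(T_U)\ :\ g_K\in H(T_K)\},
\]
where $G$ is a smooth separated group scheme of finite type over a dense open $U\subset S$ and $H\subset G_K$ is a closed subgroup scheme.
\end{defi}

The sheaf $\N_A$ is of group type, and so is the kernel of a homomorphism from a charted group to a sheaf of group type. A nonzero arc of $F$ over a domain $B$ has a Taylor expansion $vt^m+O(t^{m+1})$ in $G_K$, whose \emph{leading coefficient} $v\neq0$ lies in $\lie G_K\otimes_R B$. The derivatives at $0$ of the arcs over $B$ form a $B$-module $L(F,B)$, as one sees by adding arcs and rescaling $t$. We put $L(F)=L(F,R)$.

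\begin{defi}
A sheaf $F$ of group type is \emph{saturated} if $L(F)$ is a finite $R$-module and, for every smooth $R$-domain $B$, the leading coefficient of every nonzero arc over $B$ lies in $L(F)\otimes_RB$.
\end{defi}

\subsection{Two lemmas}

The restriction of a sheaf $F$ to the small \'etale site of $S$ is represented by an \'etale group algebraic space $E(F)$ \cite[V.1.5]{Milne}. It comes with a homomorphism $E(F)\to F$.

\begin{lem}\label{lem:weil}
Let $\phi\colon G\to F$ be a homomorphism from a smooth group space to a sheaf. If all arcs of $F$, over all smooth $R$-algebras, lift to arcs of $G$, then $G\times E(F)\to F$ is surjective.
\end{lem}

\begin{proof}
All germs lift, by induction on $r$. Indeed, $\gamma(t_1,\dots,t_r)-\gamma(t_1,\dots,t_{r-1},0)$ is an arc over an \'etale neighbourhood in $\A^{r-1}_B$.

We now use Weil's difference trick. Let $x\in F(T)$, with $T$ affine and \'etale over $\A^r_S$, and let $a\in T$ lie over $s\in S$. Then $\mathrm{pr}_1^*x-\mathrm{pr}_2^*x$ is a germ along the diagonal. So it lifts to $G$ on an \'etale scheme $\Omega\to T\times_ST$ whose image contains the diagonal. This image meets $\{a\}\times_sT_s$ in a nonempty open subset, and the points of $T_s$ which are finite separable over $s$ are dense. Hence there are an \'etale $S'\to S$ and an $S$-map $\sigma\colon S'\to T$ such that $(\mathrm{id}\times\sigma)^{-1}\Omega$ has a point above $a$. On this \'etale $T$-scheme, $x$ is the sum of $x\circ\sigma\in E(F)(S')$ and of a section in the image of $\phi$.
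\end{proof}

\begin{lem}\label{lem:smoothlocus}
Let $Z/S$ be a group algebraic space, locally of finite type and smooth along its unit section. Every morphism from a smooth $S$-scheme to $Z$ factors through the smooth locus of $Z/S$.
\end{lem}

\begin{proof}
By translation, $Z_T\to T$ is smooth along any section. The smooth locus commutes with flat base change.
\end{proof}

\section{Approximation for group laws}\label{sec:approx}

In this section, $R$ is any Noetherian ring. The argument borrows from N\'eron's smoothening of groups \cite[7.1]{BLR}, from Tougeron's implicit function theorem, and from the reduction to the case of fields in Popescu's theorem. We drop associativity, so that laws can be lifted from quotients of $R$.

\subsection{Laws and stable sets}

\begin{defi}
A \emph{law} in $n$ variables is an element $\mu\in R\{x,y\}^n$ with $\mu(x,0)=x$ and $\mu(0,y)=y$. A \emph{morphism} $\pi\colon\mu'\to\mu$ is a tuple $\pi\in R\{x'\}^n$ without constant term, with $\pi(\mu'(x',y'))=\mu(\pi(x'),\pi(y'))$. A \emph{formal point} is a tuple $\gamma\in R[[t_1,\dots,t_r]]^n$ without constant term, for some $r$. A nonempty set $\Gamma$ of formal points is \emph{stable} if it contains $\mu(\gamma(t),\gamma'(t'))$ for all $\gamma,\gamma'\in\Gamma$, written in disjoint variables.
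\end{defi}

\begin{thm}\label{thm:approx}
Let $\mu$ be a law, $\Gamma$ a stable set and $N$ a finite $R$-module. Suppose that $\varphi\in N\otimes_RR\{x\}$ vanishes on $\Gamma$. Then there is a morphism of laws $\pi\colon\mu'\to\mu$ with $\varphi\circ\pi=0$, such that every element of $\Gamma$ is the image by $\pi$ of a formal point.
\end{thm}

We call such a $\pi$ a \emph{solution}. The preimage of $\Gamma$ under $\pi$ is again stable.

\begin{lem}\label{lem:laws}
Let $\mu$ be a law in $n$ variables.
\begin{enumerate}
\item Let $\kappa\colon R^m\to R^n$ be linear, with $\mu(\kappa X,\kappa Y)\in\kappa(R\{X,Y\}^m)$. Then $\kappa$ is a morphism from some law to $\mu$.
\item Let $\mu'$ be a law, and suppose that $\pi_0(x')$ has no constant term and is a morphism $\mu'\to\mu$ modulo $(a_1,\dots,a_s)\subset R$. Then $\pi_0(x')+\sum a_jz_j$, where each $z_j$ is an $n$-tuple of new variables, is a morphism from some law to $\mu$.
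\end{enumerate}
\end{lem}

\begin{proof}
(1) Write $\mu(\kappa X,\kappa Y)=\kappa(X+Y+\epsilon(X,Y))$. We may replace $\epsilon$ by
\begin{equation}\label{eq:axes}
\epsilon(X,Y)-\epsilon(X,0)-\epsilon(0,Y)+\epsilon(0,0),
\end{equation}
and then $X+Y+\epsilon$ is a law.

(2) Write the product law $\mu'\times\mu$ in the coordinates $(x',x-\pi_0(x'))$. Apply (1) to $\kappa(x',z)=(x',\sum a_jz_j)$, and compose with the projection to $\mu$.
\end{proof}

\subsection{Homogeneity}

\begin{lem}\label{lem:homog}
Suppose that $R$ is a domain and $\Gamma$ is stable. Let $I\subset R\{x\}$ be the ideal of series vanishing on $\Gamma$. There are $h=(h_1,\dots,h_c)\in I^c$ and a $c\times n$ matrix $\ell$ of rank $c$ over $R$ such that:
\begin{enumerate}
\item the Jacobian matrix of $h(\mu(x,y))$ with respect to $y$, at $y=0$, is congruent to $\ell$ modulo $I$;
\item the formal points killing $h$ kill $I$, and they form a stable set.
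\end{enumerate}
\end{lem}

\begin{proof}
Let $K=\Frac R$ and $\O=R\{x\}\otimes_R K$. Each $\gamma\in\Gamma$ defines a prime ideal $I_\gamma$ of $R\{x\}$, and $I_{\mu(\gamma,\gamma')}\subset I_\gamma\cap I_{\gamma'}$. Descending chains of primes are finite, so $I=I_\gamma$ for some $\gamma$. Thus $\O/I\O$ embeds in a power series ring over $K$, and its fraction field is separable over $K$. Let $c$ be the height of $I\O$. Let $\mathcal J\subset\O$ be generated by $I$ and the $c\times c$ minors of Jacobian matrices of elements of $I$. By the Jacobian criterion, the primes containing $\mathcal J$ have height $>c$.

Call an ideal $\mathfrak a\subset\O$ \emph{invariant} if, for all $f\in\mathfrak a$ and $\gamma\in\Gamma$, the series $f(\mu(x,\gamma(t)))\in\O[[t]]$ has its coefficients in $\mathfrak a$. The ideal $I\O$ is invariant because $\Gamma$ is stable. By the chain rule, so is $\mathcal J$, since the matrix $\partial_x\mu(x,\gamma(t))$ is the identity modulo $(t)$.

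For a field $E\supset K$, let $\mathfrak P_E\subset E\{y\}$ be the ideal of series vanishing on $\Gamma$. It is prime, by the argument above. Its intersection with $E[y]$ is $(I\O\cap K[y])\otimes_KE$, so it has height $c$. For a $K$-algebra map $w\colon\O\to E$, define
\[
\lambda_w\colon\O\to E\{y\},\qquad f\mapsto f(\mu(w,y)),
\]
using $R\{x,y\}=R\{x\}\{y\}$. The matrix $\partial_y\mu(x,0)$ is invertible over $R\{x\}$, so the $\lambda_w(x_i)-w(x_i)$ are coordinates on $E\{y\}$. As $\O$ is ind-\'etale over $K[x]$, the map $\lambda_w$ is flat.

If $w$ kills an invariant ideal $\mathfrak a$, then $\lambda_w(\mathfrak a)\subset\mathfrak P_E$. By going down, $\mathfrak a$ then lies in a prime of height $\leq c$. Therefore $\mathcal J=\O$.

Now let $w$ kill $I$. Since $\mathcal J=\O$, the set $\lambda_w(I)\subset\mathfrak P_E$ contains $c$ series with independent linear parts. They generate a prime of height $c$, which must be $\mathfrak P_E$. Taking for $w$ the origin, we see that the linear parts of $\mathfrak P_E$ form the space $\mathcal T\otimes_K E$, where $\mathcal T\subset K^n$ is spanned by the linear parts of $I$. Consider the $\O$-linear map
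\[
I\O\to(\O/I\O)^n,\qquad f\mapsto\partial_y[f(\mu(x,y))]_{y=0}.
\]
At every point $w$ of the integral scheme $\spec\O/I\O$, its image spans $\mathcal T\otimes_K E$. So its image is $\mathcal T\otimes_K\O/I\O$. Lifting a basis of $\mathcal T$ and clearing denominators gives $h$ and $\ell$ as in (1).

The $h_i$ generate $\mathfrak P_E$ for every $E$, so a formal point $\gamma$ killing $h$ kills $I$. Take $E=\Frac K[[t]]$ and $w=\gamma$. Then $\lambda_w(h_i)\in\mathfrak P_E$ vanishes on every formal point $\gamma'$ killing $h$. That is, $h(\mu(\gamma,\gamma'))=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:approx}]
Let $N'\subset N$ be a submodule. If $\pi$ solves the image of $\varphi$ modulo $N'$, then by flatness $\varphi\circ\pi$ lies in $N'\otimes R\{x'\}$ and vanishes on the preimage of $\Gamma$. So the theorem for $N'$ and $N/N'$ implies it for $N$, and we reduce to $N=R/\p$ with $\p$ prime.

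Suppose that we have a solution over the ring $R/\p$. Its law lifts to a law over $R$, by \eqref{eq:axes}. Lemma~\ref{lem:laws}(2), applied to generators of $\p$, then gives a solution over $R$. By Noetherian induction, we may therefore assume that $R$ is a domain, that $N=R$, and that the theorem holds for torsion modules.

Take $I,h,\ell$ as in Lemma~\ref{lem:homog}. Choose a matrix $v$ over $R$ with $\ell v=g\cdot\mathrm{Id}$ and $g\neq0$. Apply the theorem to generators of $I$, reduced modulo $g^2$. We get a morphism $\pi_1\colon\mu_1\to\mu$, through which $\Gamma$ lifts, with $I\circ\pi_1\subset g^2R\{x'\}$. Put
\[
\pi_2(x',\zeta)=\mu(\pi_1(x'),g\zeta).
\]
After a change of coordinates, $\pi_2$ is $\pi_1(x')+g\zeta'$. By Lemma~\ref{lem:laws}(2), it is a morphism from some law to $\mu$. By Taylor's formula and Lemma~\ref{lem:homog}(1),
\[
h\circ\pi_2=g\,\ell\zeta+g^2\rho,
\]
where the entries of $\rho$ lie in $(x')+(\zeta)^2$. So $x'$ and $\zeta^*=\zeta+v\rho$ are again coordinates, and in them the equation is linear:
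\[
h\circ\pi_2=g\,\ell\zeta^*.
\]

Choose $\kappa_0\colon R^s\to R^n$ with image $\ker\ell$, and put $\kappa(x',z)=(x',\kappa_0z)$ in the new coordinates. By flatness, the kernel of $\ell$ over $R\{X,Y\}$ or $R[[t]]$ is the image of $\kappa_0$. Hence $\Gamma$ lifts through $\pi=\pi_2\circ\kappa$. The formal points killing $h$ are stable, so $\kappa$ satisfies the hypothesis of Lemma~\ref{lem:laws}(1), and $\pi$ is a morphism of laws. Finally, $\pi$ kills $h$, so it kills $\varphi\in I$.
\end{proof}

\section{Arcs and generalized Jacobians}\label{sec:jac}

\subsection{Factoring an arc}

A generalized Jacobian $\pic^0(C,Z)$ is an extension of $\pic^0_{C/S}$ by $(\Res_{Z/S}\mathbb G_m)/\mathbb G_m$. It is smooth and quasiprojective with connected fibres \cite[8.2/5, 8.4/2]{BLR}, and its Lie algebra is $H^1(C,\O(-Z))$.

\begin{prop}\label{prop:jac}
Let $F$ be of group type and $\gamma$ an arc of $F$ over $R$. There are a charted generalized Jacobian $J/S$, an arc $\alpha$ of $J$ and a homomorphism $\psi\colon J\to F$ with $\gamma=\psi\circ\alpha$.
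\end{prop}

\begin{proof}
Let $\gamma\in F(W)$, let $t$ be the coordinate on $W$ and $o=V(t)$ the zero section. By Zariski's main theorem, $W$ is open in a finite $\P^1_S$-scheme $\overline W$, on which $o$ is a Cartier divisor. We first shrink $W$, by an argument like the one used for contractions in \cite[6.7]{BLR}.

The maps $H^1(\overline W,\O((n-1)o))\to H^1(\overline W,\O(no))$ are surjections of finite $R$-modules, so they are bijective for large $n$. Then $\O(no)$ has a section which vanishes nowhere on $o$. This gives $h\colon\overline W\to\P^1_S$ with $h^{-1}(\infty)=no$. The closed set $h(\overline W\setminus W)$ misses $\infty$, so it lies in the zero locus of a nonconstant monic polynomial $Q$. Put
\[
\tau=1/Q(h),\qquad W'=\tau^{-1}(\A^1_S)\subset W.
\]
Then $W'\to\A^1_S$ is proper and quasi-affine, hence finite. It is flat by the fibral criterion, and $\tau^{-1}(0)=mo$, where $m$ is its degree. Every component of a geometric fibre of $W'/S$ meets $o$, so these fibres are integral.

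Let $\chi\in R[\tau][y]$ be the characteristic polynomial of $t$. The map $W'\to V(\chi)$ is an isomorphism over $\tau=0$, hence on an open neighbourhood $W^\circ$ of $o$. For large $k$, the polynomial $\chi$ defines a curve $C$ in the total space of $\O_{\P^1}(k)$, which is finite and flat over $\P^1_S$. Its geometric fibres over $S$ are generically those of $W'$, so they are integral. Put $Z=N\tau^{-1}(\infty)$ and $J=\pic^0(C,Z)$. As $\tau_*\O_C$ is a sum of sheaves $\O(-ik)$, the module $\lie J$ is free and $J$ is charted. Let $\alpha\colon W^\circ\to J$ be the Abel map $w\mapsto\O(w-o)$.

Let $(U,G,H)$ define $F$. By Rosenlicht's theorem \cite[III.1, V.9]{Serre}, the map $\gamma\colon W'_{\bar K}\to G_{\bar K}$ factors through a generalized Jacobian of the smooth completion of $W'_{\bar K}$, with modulus supported at infinity. For large $N$, the group $J_{\bar K}$ maps to it by pull-back. So there is a homomorphism $\bar\psi\colon J_{\bar K}\to G_{\bar K}$ with $\bar\psi\alpha=\gamma$.

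For large $q$, the map $\sigma\colon(W^\circ)^q\to J$, $(w_i)\mapsto\sum\alpha(w_i)$, is flat. Indeed, it is the finite flat map to the symmetric power, followed by a map which is smooth by Riemann--Roch. After doubling $q$ it is also surjective, since $J$ has connected fibres. The morphism $\sum\gamma(w_i)\colon(W^\circ)^q_U\to G$ descends along $\sigma$. This can be checked over $\bar K$, by flatness and separatedness, and there it equals $\bar\psi\sigma$. We obtain a homomorphism $\psi\colon J_U\to G$ with $\psi\alpha=\gamma$. Its generic fibre factors through $H$, because $\sum\gamma(w_i)$ does.
\end{proof}

\subsection{Lifting arcs}

\begin{prop}\label{prop:key}
Let $F$ be saturated, $P$ a charted group, and $\phi\colon P\to F$ a homomorphism such that $\lie\phi\colon\lie P\to L(F)$ is surjective. Then:
\begin{enumerate}
\item $\ker\phi$ is saturated, and $L(\ker\phi)=\ker(\lie\phi)$;
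\item every arc of $F$, over any smooth $R$-algebra, lifts to $P$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $B$ be a smooth $R$-domain, $Q$ a charted group over $B$ and $\theta\colon Q\to F$ a homomorphism with $\lie Q\to L(F)\otimes B$ surjective. We claim that $\ker\theta$ has a germ $\pi$ whose differential has image $\ker(\lie\theta)$.

Let $u\in\ker(\lie\theta)$. In the chart of $Q$, we construct polynomial arcs $\eta_m$ with derivative $u$, such that $\theta\eta_m=O(t^m)$. Start with $\eta_2=ut$. If $\theta\eta_m=vt^m+\cdots$, then $v\in L(F)\otimes B$ by saturation. Lift $v$ to $\tilde v\in\lie Q$, and put $\eta_{m+1}=\eta_m-\tilde vt^m$. The limit is a formal point with derivative $u$, killed by $\theta$ over $\Frac B$.

The set $\Gamma$ of all formal points killed by $\theta$ over $\Frac B$ is stable under the group law. Apply Theorem~\ref{thm:approx} over $B$ to equations of the closure, in the chart, of the generic fibre of $\ker\theta$. The solution $\pi$ is a germ of $\ker\theta$ through which $\Gamma$ lifts. This proves the claim.

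The claim for $B=R$ gives $L(\ker\phi)=\ker(\lie\phi)$. The leading coefficient of an arc of $\ker\phi$ over $B$ lies in the kernel of $\lie\phi\otimes B$, which is $\ker(\lie\phi)\otimes B$. This proves (1).

For (2), we may assume that $B$ is a domain. Write the arc as $\psi\alpha$, by Proposition~\ref{prop:jac} over $B$. The image of $\lie\psi$ consists of derivatives of arcs, so it lies in $L(F)\otimes B$. Apply the claim to $\phi+\psi\colon P_B\times J\to F$. We get a germ $(\pi_P,\pi_J)$ with $\phi\pi_P+\psi\pi_J=0$, and the differential of $\pi_J$ is surjective. So $\alpha=\pi_J\beta$ for some arc $\beta$, and $-\pi_P\beta$ is the required lift.
\end{proof}

\section{The Lie module of a N\'eron functor}\label{sec:lie}

Let $A$ be an abelian scheme over a dense open $U\subset S$, and put $L(A,R)=L(\N_A)$. Pulling back arcs shows that $L(A,R)\subset L(A,R')$ when $R\subset R'$.

\subsection{Formal curves}

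For $\p\subset R$ of height $1$, let $N_\p$ be the N\'eron model of $A_K$ over $R_\p$. A \emph{formal curve} is a point $\gamma\in A(K[[t]])$ with $\gamma(0)=0$. It is \emph{integral} if it lies in $N_\p(R_\p[[t]])$ for all $\p$. By the mapping property of $N_\p$, a morphism $W_K\to A_K$ vanishing on the zero section, with $W$ an \'etale neighbourhood in $\A^1_R$, defines an integral formal curve. Hence
\[
L(A,R)\subset\Lambda:=\bigcap_\p\lie N_\p\subset\lie A_K.
\]
Almost all the $\lie N_\p$ are localizations of one free lattice. So $\Lambda$ is finite and reflexive, and $L(A,R)$ is finite.

\begin{prop}\label{prop:alg}
If $R$ is excellent, $L(A,R)$ is the set of derivatives of integral formal curves. In particular, it is an additive functor of $A_K$.
\end{prop}

\begin{proof}
Let $\gamma$ be integral. We first show that $\gamma$ is rational over $R[[t]]$, by a finiteness argument of Grothendieck--Lefschetz type.

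Let $z\in\O_{A_K,0}$ and $g=z\circ\gamma\in K[[t]]$. The ring $\O_{A_K,0}$ is a localization of the local ring of $N_\p$ at its closed unit point. So there is $b_\p\in R_\p[[t]]$ with $b_\p(0)\neq0$ and $b_\p g\in R_\p[[t]]$. We can take $b_\p=1$ for almost all $\p$. The $R[[t]]$-module
\[
D=\bigcap_\p b_\p^{-1}R_\p[[t]]\subset K[[t]]
\]
contains $1$ and $g$, and $D/tD$ embeds in the fractional ideal $\bigcap b_\p(0)^{-1}R_\p$. As $D$ is $t$-adically separated, it is finite over $R[[t]]$. By Nakayama's lemma, $D_{(t)}$ is generated by $1$. Hence $g\in R[[t]]_{(t)}$.

In a suitable projective embedding of $A_K$, we thus have $\gamma=[a_0:\dots:a_n]$ with $a_i\in R[[t]]$ and $a_0(0)\neq0$. By Artin approximation, we may replace the $a_i$ by elements of $R\{t\}$ without changing them modulo $t^2$. Now $\gamma$ is a rational map on a connected smooth curve $W_K$, hence a morphism $W_K\to A_K$. It is still integral, and has the same derivative.

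It remains to extend $\gamma$ to $W_U$, after shrinking $W$. Let $\mathfrak q\in U$, and let $z$ be a function on an affine neighbourhood of the unit section of $A$ over $R_{\mathfrak q}$. Then $z\circ\gamma$ is a rational function on $W$, whose expansion lies in $\bigcap_{\p\subset\mathfrak q}R_\p[[t]]=R_{\mathfrak q}[[t]]$. By faithful flatness, it is regular at the point of the zero section above $\mathfrak q$. So $\gamma$ is defined along the zero section over $U$.

The components of the fibres of $W/S$ which meet the zero section form an open subscheme $W^0$ \cite[15.6.5]{EGA}. On $W^0_U$, the map $\gamma$ is defined on a fibrewise dense open, and in codimension $1$ by properness. Weil's extension theorem \cite[4.4/1]{BLR} shows that it is defined everywhere.
\end{proof}

We use the following facts from Cartier theory \cite[Chapter IV]{Zink}. Let $G$ be a commutative formal Lie group over a $\Z_{(p)}$-algebra. Its \emph{$p$-typical} curves form a group $M(G)$, functorial in $G$ and in the base ring. This group is stable under $t\mapsto ct$ and under the injective operator $V\gamma(t)=\gamma(t^p)$, and it is $V$-adically complete. Moreover:
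\begin{enumerate}
\item[(C1)] every curve is uniquely a sum $\sum_{p\nmid k}\gamma_k(t^k)$ with $\gamma_k\in M(G)$;
\item[(C2)] the derivative induces $M(G)/VM(G)\cong\lie G$.
\end{enumerate}

Suppose that $R$ is excellent and local. It is a $\Z_{(p)}$-algebra for some $p$. Let $M$ be the group of integral $p$-typical curves of $A$; it is $V$-adically complete. By uniqueness in (C1), the components of an integral curve are integral. Also, $\gamma$ is integral if $V\gamma$ is. Therefore
\begin{equation}\label{eq:MVM}
M/VM\cong L(A,R).
\end{equation}

\subsection{Base change}

\begin{prop}\label{prop:bc}
Suppose that $R$ is excellent.
\begin{enumerate}
\item Let $R'$ be the normalization of $R$ in a finite separable extension $K'$, and $A'$ an abelian variety over $K'$. Then $L(\Res_{K'/K}A',R)=L(A',R')$.
\item $L(A,R)$ commutes with localization, and $L(A,B)=L(A,R)\otimes_RB$ for every smooth $R$-domain $B$.
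\item The leading coefficient of a nonzero integral formal curve lies in $L(A,R)$.
\item If $\Q\subset R$, then $L(A,R)=\Lambda$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) We have $R'\{t\}=R\{t\}\otimes_RR'$, so the two sides have the same arcs.

(2) For $g\in tK\{t\}$ there is a nonzero $a\in R$ with $g(at)\in R[[t]]$. This is Eisenstein's theorem; it holds because a tail of $g$ satisfies an equation $y=tQ(t,y)$ with $Q\in K[t,y]$. Let $\gamma$ be an arc over $\Sigma^{-1}R$, and apply this to its coordinates in the $N_\p$. We find that $\gamma$ fails to be integral at only finitely many $\p$, and that at each of them $\gamma(at)$ is integral once $a$ is sufficiently divisible. These primes meet $\Sigma$. So $\gamma(at)$ is integral over $R$ for some $a\in\Sigma$, and $L$ commutes with localization.

Let $B$ be \'etale over $R$, with fraction field $K'$, and let $R'$ be as in (1). Then $\spec B$ is open in $\spec R'$, so $L(A,B)=B\cdot L(A,R')$. The trace $\Res_{K'/K}A_{K'}\to A_K$ and (1) show that $\Tr L(A,R')\subset L(A,R)$. The graph of $\spec B\to\spec R'$ is open and closed in $\spec(R'\otimes_RB)$. Its idempotent $\sum b_i\otimes c_i$ satisfies $v=\sum c_i\Tr(b_iv)$ for all $v\in\lie A_{K'}$. Hence $L(A,R')\subset B\cdot L(A,R)$.

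It remains to treat $B=R[x]$. An element of $L(A,B)$ has the form $\sum_{i=0}^mv_ix^i$ with $v_i\in\lie A_K$. Choose a faithfully flat \'etale $R$-algebra $B'$ containing $a_0,\dots,a_m$ with invertible differences. Specializing the arc at $x=a_j$ gives $\sum v_ia_j^i\in L(A,R)\otimes B'$ for all $j$. The Vandermonde matrix is invertible, so $v_i\in L(A,R)$.

(3) By (2), we may assume that $R$ is local. Decompose the curve by (C1). By (C2), each nonzero $\gamma_k$ is $V^e\delta$ for some $e$ and some $\delta\in M$ with nonzero derivative. So the nonzero terms $\gamma_k(t^k)$ have distinct orders $kp^e$. The leading coefficient of their sum is the derivative of one such $\delta$.

(4) For $v\in\Lambda$, the formal curve $\exp(tv)$ is integral.
\end{proof}

\begin{cor}\label{cor:sat}
Over every Noetherian normal domain $R$, the sheaf $\N_A$ is saturated.
\end{cor}

\begin{proof}
The ring $R$ is the filtered union of its normal subrings of finite type over $\Z$. An arc over a smooth $R$-domain $B$ descends, with its leading coefficient $v$, to a smooth domain $B_1$ over such a subring $R_1$. By Proposition~\ref{prop:bc}, $v\in L(A,R_1)\otimes B_1$. This module maps into $L(A,R)\otimes B$.
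\end{proof}

By a limit argument, $L(A,R)$ therefore commutes with strict localization, for any $R$.

\section{Resolutions of N\'eron functors}\label{sec:res}

\subsection{Construction}

A \emph{Lie resolution} is a complex $P_\bullet\to\N_A$ of charted groups such that $\lie P_\bullet\to L(A,R)\to0$ is exact. A Lie resolution remains one after strict localization.

\begin{lem}\label{lem:enlarge}
Every complex $Q_\bullet\to\N_A$ of charted groups is a subcomplex of a Lie resolution $P_\bullet$, in which $P_i$ is the product of $Q_i$ and of finitely many generalized Jacobians.
\end{lem}

\begin{proof}
Start with $F_0=\N_A$. Given a saturated $F_i$ receiving $Q_i$, choose finitely many arcs whose derivatives generate $L(F_i)$. Factor them by Proposition~\ref{prop:jac}, and let $P_i$ be the product of $Q_i$ and the resulting Jacobians. By Proposition~\ref{prop:key}, $F_{i+1}=\ker(P_i\to F_i)$ is saturated, and $L(F_{i+1})$ is the kernel of $\lie P_i\to L(F_i)$. It receives $Q_{i+1}$, so we can continue.
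\end{proof}

Given a Lie resolution $P_\bullet$, define inductively
\[
\mathcal F_0=\N_A,\qquad G_i=P_i\times E(\mathcal F_i),\qquad\mathcal F_{i+1}=\ker(G_i\to\mathcal F_i).
\]
Arcs of an \'etale group are trivial, so $\mathcal F_{i+1}$ has the same arcs as the kernel of the map leaving $P_i$. By Proposition~\ref{prop:key} and Lemma~\ref{lem:weil}, each map $G_i\to\mathcal F_i$ is surjective. Thus $G_\bullet$ is a resolution of $\N_A$.

Let $O$ be a strict localization of $R$, with maximal ideal $\m$. For an ideal $I\subset\m$, put $P_i(I)=\ker(P_i(O)\to P_i(O/I))$. The chart identifies this set with a power of $I$. For $i\geq0$, let $H_i(I)$ be the homology at $P_i(I)$ of the complex
\begin{equation}\label{eq:HI}
\cdots\to P_1(I)\to P_0(I)\to A(\Frac O).
\end{equation}

\begin{prop}\label{prop:truncate}
If $\pd_RL(A,R)\leq n$ and $H_n(\m)=0$ for all strict localizations of $R$, then $\mathcal F_n$ is a smooth algebraic space.
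\end{prop}

\begin{proof}
The image of $\lie P_{n+1}\to\lie P_n$ is a direct summand. Locally on $S$, the kernel of $P_{n+1}\to P_n$ therefore lies, near the unit section, in a smooth subscheme $Y$ whose tangent module is the image of $\lie P_{n+2}$. The map $P_{n+2}\to Y$ is smooth along the unit section and factors through this kernel. So the kernel equals $Y$ near the unit section.

Hence $Z=\ker(G_{n+1}\to G_n)$ is smooth along its unit section. By Lemma~\ref{lem:smoothlocus}, its smooth locus is a subgroup representing $\mathcal F_{n+2}$. So $\mathcal F_{n+1}=G_{n+1}/Z^{\mathrm{smooth}}$ is a smooth algebraic space. Its Lie algebra is a direct summand of $\lie G_n$, so the kernel of $\mathcal F_{n+1}\to G_n$ is unramified.

Let $\sigma$ be a point of this kernel with values in $O/\m$. Lift it to $\tilde\sigma\in\mathcal F_{n+1}(O)$. The image of $\tilde\sigma$ in $G_n(O)$ is a cycle in $P_n(\m)$, hence the boundary of some $y\in P_{n+1}(\m)$. Since $\mathcal F_{n+1}(O)\to G_n(O)$ is injective, $\tilde\sigma$ is the image of $y$, and $\sigma=0$. So $\mathcal F_{n+1}\to G_n$ is a monomorphism, and $\mathcal F_n=G_n/\mathcal F_{n+1}$ is a smooth algebraic space.
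\end{proof}

\subsection{The length}

\begin{lem}\label{lem:eval}
Let $G$ be a formal Lie group over a Noetherian local $\Z_{(p)}$-domain $D$. Let $f\in D$ be nonzero and $\widehat D$ the $f$-adic completion. Put $\Phi\delta(t)=\delta(t^p)-\delta(f^{p-1}t)$. Then
\[
0\to M(G)\xrightarrow{\ \Phi\ }M(G)\xrightarrow{\ t=f\ }G(f\widehat D)\to0
\]
is exact. In particular, $\Phi$ is bijective if $f$ is a unit.
\end{lem}

\begin{proof}
The operator $\Phi$ multiplies leading coefficients by nonzero elements, so it is injective. Clearly $\Phi\delta(f)=0$. Choose $e_i\in M(G)$ whose derivatives form a basis of $\lie G$. Then $(u_i)\mapsto\sum e_i(u_i)$ is a system of coordinates on $G$.

Let $x\in G(f^j\widehat D)$, and let $q$ be the largest power of $p$ with $q\leq j$. Then $x$ is congruent modulo $f^{j+1}$ to the value at $f$ of a curve $\sum e_i(c_if^{j-q}t^q)$. Successive approximation gives surjectivity.

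Let $\gamma(f)=0$. Suppose that we have found $\delta$ with $\gamma-\Phi\delta=\beta(t^q)$, where $q$ is a power of $p$ and $\beta\in M(G)$. By (C2), $\beta(t)=\sum e_i(c_it)+\beta_1(t^p)$. As $\beta(f^q)=0$, we get $c_if^q\in f^{pq}D$, so $c_i=f^{(p-1)q}c_i'$. Put $\rho(t)=\sum e_i(c'_it)$. Then
\[
\gamma-\Phi\bigl(\delta-\rho(t^q)\bigr)=(\beta_1+\rho)(t^{pq}).
\]
Starting from $\delta=0$ and $q=1$, these corrections converge $t$-adically.
\end{proof}

\begin{prop}\label{prop:principal}
For every nonzero $f\in\m$ and every $i\geq0$, we have $H_i(fO)=0$.
\end{prop}

\begin{proof}
Let $x\in P_i(fO)$ be a cycle, and let $Q_\bullet$ be the complex $P_{i+1}\to\cdots\to P_0$. The data $A$, $Q_\bullet$, $f$, $x$ descend to a normal local ring $D$, dominated by $O$ and essentially of finite type over $\Z$. Over $D$, enlarge $Q_\bullet$ to a Lie resolution $P'_\bullet$.

\emph{Step 1: $x$ is a boundary in $P'_\bullet(fO)$.} Let $M$ be as in \eqref{eq:MVM}, over $D$. The complex $M(P'_\bullet)\to M\to0$ is exact modulo $V$. Its terms are $V$-adically complete and $V$ is injective on them, so it is exact. By Lemma~\ref{lem:eval}, $P'_\bullet(f\widehat D)$ is then a resolution of the group $M/\Phi M$. So $x$ is a boundary over $\widehat D$ if $i\geq1$.

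If $i=0$, write $x=\eta(f)$ with $\eta\in M(P'_0)$, and let $\gamma\in M$ be the image of $\eta$. For each prime $\p\subset D$ of height $1$, the homomorphism $P'_0\to N_\p$ over $D_\p$ kills $x$. By Lemma~\ref{lem:eval} over $D_\p$, we have $\gamma=\Phi\delta_\p$ with $\delta_\p\in M(N_\p)$. Since $\Phi$ is injective over $\Frac D$, all the $\delta_\p$ are the same curve, which is thus integral. So $\gamma\in\Phi M$, and $x$ is again a boundary over $\widehat D$.

By Artin approximation, $x$ is a boundary over the henselization of $(D,f)$. This ring maps to $O$.

\emph{Step 2: $x$ is a boundary in $Q_\bullet(fO)$.} Over $O$, enlarge $P'_\bullet$ to a Lie resolution $P''_\bullet$. The quotient $C_\bullet=P''_\bullet/Q_\bullet$ is a complex of charted groups, and $\lie C_\bullet$ is exact in degrees $\leq i+1$. So $C_1\to C_0$ is smooth along the unit section. It is therefore surjective on $fO$-points, by Hensel's lemma, and its kernel is smooth along the unit section. Repeating this argument, we find that $C_\bullet(fO)$ is exact in degrees $\leq i+1$. Hence $H_i(Q_\bullet(fO))\to H_i(P''_\bullet(fO))$ is injective, and we conclude by Step 1.
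\end{proof}

\begin{cor}\label{cor:MV}
If $O$ is regular of dimension $d$, then $H_i(\m)=0$ for all $i\geq d-1$.
\end{cor}

\begin{proof}
For ideals $I,J\subset\m$, the sequence
\[
0\to P_i(I\cap J)\to P_i(I)\oplus P_i(J)\to P_i(I+J)\to0
\]
is exact, as one sees in the chart. Together with the analogous sequence for the last term of \eqref{eq:HI}, it gives exact sequences
\[
H_i(I)\oplus H_i(J)\to H_i(I+J)\to H_{i-1}(I\cap J)\qquad(i\geq1).
\]
Let $x_1,\dots,x_d$ be regular parameters. We show that $H_i(g\cdot(x_1,\dots,x_m))=0$ for all $g\neq0$ and $i\geq m-1$. For $m=1$ this is Proposition~\ref{prop:principal}. For $m\geq2$, take $I=g\cdot(x_1,\dots,x_{m-1})$ and $J=(gx_m)$. Then $I\cap J=gx_m\cdot(x_1,\dots,x_{m-1})$, and we conclude by induction.
\end{proof}

\begin{thm}\label{thm:main}
Theorem \ref{intro:main} holds.
\end{thm}

\begin{proof}
For (1), apply Lemma~\ref{lem:enlarge} with $Q_\bullet=0$ and take the associated resolution $G_\bullet$.

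For (2), the module $L(A,R)$ is finite and torsion-free, so its projective dimension is at most $d-1$. By Corollary~\ref{cor:MV} and Proposition~\ref{prop:truncate}, $\mathcal F_{d-1}$ is a smooth algebraic space. Replacing $G_{d-1}$ by it gives a resolution of length $d-1$.

For (3), N\'eron models glue, so we may assume that the semi-abelian extension $P$ is charted. It is the identity component of each $N_\p$ \cite[7.4/3]{BLR}, so $\lie P\subset L(A,R)\subset\Lambda=\lie P$. By Lemma~\ref{lem:enlarge} and its proof, there is a Lie resolution consisting of $P$ alone. The map $P(O)\to A(\Frac O)$ is injective, so Proposition~\ref{prop:truncate} applies with $n=0$.
\end{proof}

We use algebraic $n$-stacks in the sense of Simpson \cite{Simpson}, with atlases locally of finite type. The $0$-stacks are algebraic spaces, and the quotient of a smooth groupoid in algebraic $(n-1)$-stacks is an algebraic $n$-stack.

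\begin{cor}\label{cor:stack}
Let $S$ be a regular locally Noetherian scheme of finite dimension $d\geq1$, and $A$ an abelian scheme over a dense open $U$. There is a unique smooth algebraic $(d-1)$-stack over $S$ whose restriction to smooth $S$-schemes is $\N_A$.
\end{cor}

\begin{proof}
Over a connected affine open, take a resolution $G_\bullet$ of length $n=d-1$. As a complex on all $S$-schemes, it defines a stack which restricts to $\N_A$. This stack is the quotient of $G_0$ by the group stack attached to $G_n\to\cdots\to G_1$. By induction, it is a smooth algebraic $n$-stack.

For a smooth algebraic stack $\mathcal X$, morphisms $\mathcal X\to\mathcal Y$ are the same as morphisms between the restrictions to smooth schemes. This is Yoneda's lemma when $\mathcal X$ is a scheme, and follows in general by induction, using the \v Cech nerve of an atlas. So the local stacks are unique, and they glue.
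\end{proof}

\section{Optimality}\label{sec:opt}

In this section, $R$ is excellent.

\subsection{Length and projective dimension}

\begin{lem}\label{lem:pd}
If $\N_A$ has a resolution $G_\bullet$ of length $n$, then $\pd_RL(A,R)\leq n$.
\end{lem}

\begin{proof}
Let $O$ be a strict localization of $R$. The rings $O$ and $O[[t]]$ are strictly henselian, and they are filtered colimits of smooth $R$-algebras by Popescu's theorem \cite[Tag 07GC]{Stacks}. So the resolution stays exact on their points. Passing to $p$-typical curves, we find that $M(G_\bullet)\to M$ is exact at each $M(G_i)$. Arcs of $\N_A$ over $O$ lift to $G_0$, so $M(G_0)\to M$ is surjective modulo $V$, hence surjective. As $V$ is injective on all terms, reduction modulo $V$ shows that $\lie G_\bullet\otimes O$ resolves $L(A,O)$.
\end{proof}

\begin{lem}\label{lem:char0}
Let $O$ be a regular strict localization of $R$ which contains $\Q$ and has dimension at most $n+2$. Then $\pd_OL(A,O)\leq n$, and $H_n(\m)=0$ for every Lie resolution.
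\end{lem}

\begin{proof}
The module $L=L(A,O)$ is reflexive by Proposition~\ref{prop:bc}(4), which gives the first claim. Let $\widehat O$ be the completion. The logarithm identifies $P_\bullet(\m\widehat O)$ with $\lie P_\bullet\otimes\m\widehat O$. By Artin approximation, $H_n(\m)$ embeds in $\Tor_n^O(L,\m\widehat O)$. This group is zero if $n\geq1$.

If $n=0$, then $L$ is free and the group is torsion-free. So it suffices to show that $H_0(\m)$ is finite. Choose a smooth subscheme $Y\subset P_0$ through the unit section, whose tangent module maps isomorphically to $L$. After shrinking $Y$, the map $Y\to A$ is \'etale over $\Frac O$. The map $Y\times P_1\to P_0$ is smooth along the unit section, so every class in $H_0(\m)$ is represented by a point of $Y(O)$. These points lie in one fibre of a quasi-finite map.
\end{proof}

\subsection{Jacobians with large projective dimension}

From now until Theorem~\ref{thm:opt}, $R$ is local of positive dimension. Fix an elliptic curve $\mathcal E$ over $R$; one of $y^2+y=x^3$ and $y^2=x^3-x$ will do.

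\begin{lem}\label{lem:summand}
Let $R'$ be the normalization of $R$ in a finite separable extension $K'$. Let $C'/K'$ be a smooth proper connected curve with a rational point. There is a smooth proper geometrically connected curve $C/K$ such that $L(\pic^0_{C'},R')$ is a direct summand of the $R$-module $L(\pic^0_C,R)$. In particular, $R'$ is a direct summand of such a module.
\end{lem}

\begin{proof}
By Riemann--Roch, there is a map $C'\to\P^1_{K'}$ whose degree $m$ is invertible in $R$. Compose it with a general element of $\mathrm{PGL}_2(K')$. Since $K$ is infinite and $\Res_{K'/K}\mathrm{PGL}_2$ is rational, its conjugates $C'_\sigma\to\P^1$ then have pairwise disjoint branch loci. Their fibre product is smooth. It is connected because $\P^1$ is simply connected, and it descends to a curve $C/K$.

Pull-back and norm give $K$-homomorphisms $\Res\pic^0_{C'}\to\pic^0_C\to\Res\pic^0_{C'}$. The off-diagonal components of the composite factor through $\pic^0_{\P^1}=0$. So the composite is multiplication by $m^{[K':K]-1}$, and we conclude by Proposition~\ref{prop:bc}(1). For the last claim, take $C'=\mathcal E_{K'}$.
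\end{proof}

The next result is related to a theorem and a question of Bhatt, Iyengar and Ma \cite{BIM} on absolute integral closures; see also \cite{Patankar}. We use Avramov's theorem as in \cite{Majadas}.

\begin{prop}\label{prop:singular}
If $R$ is not regular, then $\pd_RL(\pic^0_C,R)=\infty$ for some curve $C/K$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:summand}, it suffices to show that $R$ is regular if all the normalizations $R'$ have finite projective dimension. Let $(\bar R,\bar\m,\bar k)$ be the localization, at a maximal ideal, of the normalization of $R$ in a separable closure of $K$.

Fix a prime $l\neq\operatorname{char}K$, and define $s\colon\bar\m\to\bar\m\otimes_{\bar R}\bar\m$ by $s(u^l)=u\otimes u^{l-1}$. This is well defined, and $u^l\otimes v^l=uv\otimes(uv)^{l-1}$. So $a\otimes b=s(ab)$ for all $a,b\in\bar\m$. Therefore
\[
s(u^l-v^l)=(u-v)\otimes\sum_{i=0}^{l-1}u^iv^{l-1-i}=s(u^l)-s(v^l),
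\]
since the sum telescopes. Thus $s$ is an additive left inverse of the multiplication $\bar\m\otimes\bar\m\to\bar\m$. Hence $\Tor_2^{\bar R}(\bar k,\bar k)=0$, and its quotient, the Andr\'e--Quillen homology group $H_2(\bar R,\bar k,\bar k)$, vanishes too.

Avramov's theorem \cite{Avramov,ABM} states that $H_2(R,k',k')\to H_2(R'',k',k')$ is injective for every local map $R\to(R'',k')$ of Noetherian local rings of finite flat dimension. Now $\bar R$ is a filtered colimit of such rings $R''$, and $H_2$ commutes with filtered colimits. So $H_2(R,k,k)\otimes_k\bar k=0$, where $k$ is the residue field of $R$. This means that $R$ is regular \cite[VI.26]{Andre}.
\end{proof}

\begin{prop}\label{prop:sharp0}
If $R\supset\Q$ is regular of dimension $d\geq3$, then $\pd_RL(\pic^0_C,R)\geq d-2$ for some curve $C/K$.
\end{prop}

\begin{proof}
Let $B$ be the section ring of an ample line bundle on an abelian variety of dimension $d-1$ over $\Q$. It is normal, and has depth $2$ at the vertex because $H^1(\O)\neq0$. So it has projective dimension $d-2$ over a graded Noether normalization $\Q[x_1,\dots,x_d]$.

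Send the $x_i$ to regular parameters of $R$. The map $\Q[x]\to R$ is regular, since its composite with $R\to\widehat R=k[[x]]$ is. So $R'=B\otimes_{\Q[x]}R$ is normal, local and finite over $R$, with $\pd_RR'=d-2$. Apply Lemma~\ref{lem:summand}.
\end{proof}

The last construction is a variant of the Raynaud--Ogus--Gabber example \cite{dJO}, using the groups of Sekiguchi, Oort and Suwa \cite{SOS}.

\begin{prop}\label{prop:sharpp}
If $R$ is regular of dimension $d\geq2$ and residue characteristic $p>0$, then $\pd_RL(\pic^0_C,R)\geq d-1$ for some curve $C/K$.
\end{prop}

\begin{proof}
\emph{Step 1: a finite extension.} There are a normalization $R'$ as in Lemma~\ref{lem:summand}, and a localization $(O,\m,k)$ of $R'$ at a maximal ideal, with parameters $x_1,\dots,x_d$ such that each $x_i^p$ divides $p$. If $p=0$ in $R$, take $O=R$. Otherwise, choose parameters $p,y_1,\dots,y_{d-1}$ of $R$, and let the $x_i^p$ be the roots of $X^d+y_1X^{d-1}+\dots+y_{d-1}X+p$.

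\emph{Step 2: a group scheme.} The polynomial $f_i(u)=((1+x_iu)^p-1)/x_i^p$ is monic, with coefficients in $O$. Its zero scheme $H_i$ is a finite flat group for the law $u+u'+x_iuu'$. The homomorphism $\theta_i\colon H_i\to\mu_p$, $u\mapsto1+x_iu$, is an isomorphism where $x_i\neq0$, and is trivial over $k$. By Raynaud's theorem \cite[3.1.1]{BBM}, $H_i$ embeds in a projective abelian scheme $B_i/O$. Put
\[
Q=\Bigl(\mu_p\times\prod B_i\Bigr)\Big/\prod H_i,\qquad B=\prod B_i/H_i,
\]
where $H_i$ maps to $\mu_p$ by $\theta_i$. Then $Q$ is a $\mu_p$-torsor over $B$, and $Q_k=\mu_p\times B_k$. Where some $x_i\neq0$, it is a quotient of $\prod B_j$, hence an abelian scheme. Let $A$ be its generic fibre.

\emph{Step 3: a tangent vector.} Write $p=cx_1^p$. The equation $f_1(u)=c\epsilon$ defines an $H_1$-torsor $T$ over $O[\epsilon]/(\epsilon^2)$, trivial modulo $\epsilon$. On it, $(1+x_1u)^p=(1+\epsilon)^p$. So $(1+x_1u)(1-\epsilon)$ is an equivariant map $T\to\mu_p$. Equivariant maps $T\to B_1$ form a torsor under the smooth group $B_1$, so the inclusion $H_1\subset B_1$ lifts to one.

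The two maps descend to a vector $v\in\lie(Q/O)$, whose reduction has nontrivial component $1-\epsilon$ in $\mu_p$. Away from the closed point, $L(A,O)$ agrees with $\lie Q$. Hence $\m^Nv\subset L(A,O)$ for some $N$.

Let $D$ be the local ring of the normalized blow-up of $\m$ at a generic point of the exceptional divisor. It is an excellent discrete valuation ring, with infinite residue field $\kappa$. As $A$ is isogenous to $B_{K'}$, it extends to an abelian scheme $\mathcal A/D$. The map $\mathcal A\to B_D$ lifts to $Q_D$, by normality. The composite $\mathcal A_\kappa\to Q_\kappa\to\mu_p$ is trivial, so $v\notin\lie\mathcal A$.

\emph{Step 4: a curve.} Let $g=\dim A\geq2$. By Bertini's theorem over $\kappa$, there is a smooth relative curve $\mathcal C\subset\mathcal A^\vee$ through the unit section, cut out by $g-1$ ample hypersurfaces. On an abelian variety of dimension $g$, anti-ample line bundles have no cohomology in degrees $<g$. The Koszul complex then shows that $\mathcal C$ has connected fibres and that $H^1(\mathcal A^\vee_\kappa,\O)\to H^1(\mathcal C_\kappa,\O)$ is injective.

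So $\lie\mathcal A$ is a direct summand of $\lie\pic^0_{\mathcal C/D}$. Let $C'$ be the generic fibre of $\mathcal C$, and $w$ the image of $v$ in $\lie\pic^0_{C'}$. Then $w$ does not lie in $L(\pic^0_{C'},D)$, hence not in $L(\pic^0_{C'},O)$, whereas $\m^Nw$ does. So $L(\pic^0_{C'},O)$ has depth $1$. Therefore $L(\pic^0_{C'},R')$ has depth $1$ over $R$, and projective dimension $d-1$. Apply Lemma~\ref{lem:summand}.
\end{proof}

\begin{thm}\label{thm:opt}
Theorem \ref{intro:opt} holds.
\end{thm}

\begin{proof}
Clearly (1) implies (2). Assume (3). At primes of positive residue characteristic, $L(A,R)$ is torsion-free over a regular local ring of dimension at most $n+1$, and Corollary~\ref{cor:MV} applies. At the other primes, Lemma~\ref{lem:char0} applies. So the hypotheses of Proposition~\ref{prop:truncate} hold, and we get (1).

Suppose that (3) fails at a prime $\p$. By Proposition~\ref{prop:singular}, \ref{prop:sharp0} or \ref{prop:sharpp}, there is a curve $C/K$ such that $L(\pic^0_C,R_\p)$ has projective dimension $>n$. It spreads out to a smooth proper curve over a dense open of $\spec R$. By Lemma~\ref{lem:pd}, its Jacobian violates (2).
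\end{proof}

\begin{thebibliography}{HMOP23}

\bibitem[ABM22]{ABM} S.~Alvite, N.\,G.~Barral and J.~Majadas, \emph{On a theorem of Gulliksen on the homology of local rings}, arXiv:2207.02153 (2022).

\bibitem[And74]{Andre} M.~Andr\'e, \emph{Homologie des alg\`ebres commutatives}, Springer, 1974.

\bibitem[Avr82]{Avramov} L.\,L.~Avramov, \emph{Descente des d\'eviations par homomorphismes locaux et g\'en\'eration des id\'eaux de dimension projective finie}, C.~R.~Acad.\ Sci.\ Paris \textbf{295} (1982), 665--668.

\bibitem[BBM82]{BBM} P.~Berthelot, L.~Breen and W.~Messing, \emph{Th\'eorie de Dieudonn\'e cristalline II}, Lecture Notes in Math.\ 930, Springer, 1982.

\bibitem[BIM19]{BIM} B.~Bhatt, S.\,B.~Iyengar and L.~Ma, \emph{Regular rings and perfect(oid) algebras}, Comm.\ Algebra \textbf{47} (2019).

\bibitem[BLR90]{BLR} S.~Bosch, W.~L\"utkebohmert and M.~Raynaud, \emph{N\'eron Models}, Springer, 1990.

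\bibitem[dJO97]{dJO} A.\,J.~de Jong and F.~Oort, \emph{On extending families of curves}, J.~Algebraic Geom.\ \textbf{6} (1997).

\bibitem[GD66]{EGA} A.~Grothendieck and J.~Dieudonn\'e, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique IV, troisi\`eme partie}, Publ.\ Math.\ IH\'ES \textbf{28} (1966).

\bibitem[Hol19]{Holmes} D.~Holmes, \emph{N\'eron models of Jacobians over base schemes of dimension greater than 1}, J.~reine angew.\ Math.\ \textbf{747} (2019), 109--145.

\bibitem[HMOP20]{HMOP} D.~Holmes, S.~Molcho, G.~Orecchia and T.~Poiret, \emph{Models of Jacobians of curves}, arXiv:2007.10792 (2020).

\bibitem[KW26]{KW} S.~Kaib and A.~Werner, \emph{Abeloid varieties over higher rank valued fields: Raynaud uniformization and N\'eron models}, arXiv:2610.01354 (2026).

\bibitem[Kim24]{Kim} Y.-J.~Kim, \emph{The N\'eron model of a higher-dimensional Lagrangian fibration}, arXiv:2410.21193 (2024).

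\bibitem[Maj12]{Majadas} J.~Majadas, \emph{A descent theorem for formal smoothness}, arXiv:1209.5055 (2012).

\bibitem[Mil80]{Milne} J.\,S.~Milne, \emph{\'Etale Cohomology}, Princeton Univ.\ Press, 1980.

\bibitem[N\'er64]{Neron} A.~N\'eron, \emph{Mod\`eles minimaux des vari\'et\'es ab\'eliennes sur les corps locaux et globaux}, Publ.\ Math.\ IH\'ES \textbf{21} (1964).

\bibitem[Ore18]{Orecchia} G.~Orecchia, \emph{A criterion for existence of N\'eron models of Jacobians}, arXiv:1806.05552 (2018).

\bibitem[Pat22]{Patankar} S.~Patankar, \emph{Vanishing of Tors of absolute integral closures in equicharacteristic zero}, arXiv:2212.09025 (2022).

\bibitem[Poi22]{Poiret} T.~Poiret, \emph{N\'eron models of Jacobians over bases of arbitrary dimension}, \'Epijournal G\'eom.\ Alg\'ebrique \textbf{6} (2022), Article 17.

\bibitem[Ray70]{Raynaud} M.~Raynaud, \emph{Sp\'ecialisation du foncteur de Picard}, Publ.\ Math.\ IH\'ES \textbf{38} (1970), 27--76.

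\bibitem[SOS89]{SOS} T.~Sekiguchi, F.~Oort and N.~Suwa, \emph{On the deformation of Artin--Schreier to Kummer}, Ann.\ Sci.\ \'Ec.\ Norm.\ Sup.\ \textbf{22} (1989), 345--375.

\bibitem[Ser59]{Serre} J.-P.~Serre, \emph{Groupes alg\'ebriques et corps de classes}, Hermann, 1959.

\bibitem[Sim96]{Simpson} C.~Simpson, \emph{Algebraic (geometric) $n$-stacks}, arXiv:alg-geom/9609014 (1996).

\bibitem[Stacks]{Stacks} The Stacks Project Authors, \emph{The Stacks Project}, \url{https://stacks.math.columbia.edu}.

\bibitem[Zin84]{Zink} T.~Zink, \emph{Cartiertheorie kommutativer formaler Gruppen}, Teubner, 1984.

\end{thebibliography}
\end{document}
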